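\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\title{\bf A computational Cram\'er--Rao bound for regression with unimodal errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper asks how accurately a $d$-dimensional regression coefficient can be estimated in polynomial time when the error law has fine-scale structure, as it does under strong heteroscedasticity. We prove a computational version of the Cram\'er--Rao inequality for every unimodal error density of polynomially bounded scale and slope. To reach error $r$ from $n$ observations, an efficient estimator needs $nr^2I(r)\ge d^{1-o(1)}$, where $I(r)$ is the Fisher information of the error law after Gaussian smoothing at scale $r$. The bound assumes that noisy sparse parities are hard for circuits. Binary parities suffice when the density has no tall spike, and the general case uses a polynomial modulus. The bound follows from a reduction that applies to arbitrary weak single-index models and shows that information of Hermite degree above $d^{\eps}$ cannot be exploited efficiently. Up to factors $d^{\eps}$ and at any polynomial precision, we obtain the threshold conjectured by Compton and Schramm for planted regression, and the optimality of the spectral method for finding a hyperplane among Gaussian outliers.
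\end{abstract}

\section{Introduction}
\label{sec:intro}

Regression data are often pooled from sources of very different quality. The errors then follow a scale mixture, whose density may have a narrow peak that carries far more information than the rest of the distribution. An estimator with unlimited running time can search for the coefficient that aligns many residuals with this peak. Whether polynomial-time estimators can attain the optimal rates in such heterogeneous problems was raised as an open question in \cite{maleki}.

Formally, we observe $Y_i=X_i^\top\beta+\zeta_i$ for $i\le n$, where $X_i\sim N(0,I_d)$ and the errors $\zeta_i$ have density $p$. The classical Cram\'er--Rao bound places the squared error at $d/\{nI(0)\}$, with $I(0)$ the Fisher information of $p$. At a candidate that lies at distance $r$ from $\beta$, however, the residuals have density $p*N(0,r^2)$. A local search therefore sees only the Fisher information $I(r)$ of this smoothed law. The question is whether all efficient estimators are limited in the same way. Compton and Schramm \cite{CS} isolated the basic instance, in which $n_0$ errors vanish and the others are standard normal. Exhaustive search succeeds when $n_0>d$, and their algorithm succeeds when $n_0\gg d^{3/4}n^{1/4}$. They conjectured that the range in between is hard, and supported this with a statistical query lower bound.

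A proof by reduction faces two obstacles. The error law is prescribed, so it cannot be tailored to resemble a cryptographic distribution. Moreover, the low-order moments of the data depend on the unknown direction. A reduction must reproduce this dependence without knowing the direction, and the natural substitute, a nearby known direction, leaves a detectable trace well below the threshold.

We overcome both obstacles. The results are as follows.
\begin{enumerate}
\item For single-index models with a weak signal and an arbitrary link, which may depend on $d$, we show that the direction cannot be estimated efficiently when the information of Hermite degree at most $d^\eps$ is below $d^{1-\eps}$. The total information may be far larger than $d$.
\item We deduce the bound $r^2\ge d^{1-o(1)}/\{nI(r)\}$ for each unimodal error density. It holds even if the estimator knows the density.
\item We obtain lower bounds with the correct exponents for planted regression and for hyperplane recovery.
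\end{enumerate}
All of these statements are conditional on the hardness of noisy sparse parities (Assumption~\ref{ass:parity}). The reduction itself is unconditional. Its main ingredient is an approximate deconvolution, accurate in total variation, which simulates a weakly informative sample from one noisy copy of the parameter.

\paragraph{Related work.}
Evidence of hardness for these problems is of two kinds. (a) Lower bounds against statistical queries or low-degree polynomials are known for non-Gaussian component analysis \cite{DKS}, single-index models \cite{DPLB}, noiseless regression with oblivious contamination \cite{DGKLP}, and planted regression \cite{CS}, which is the closest work to ours. We use the Hermite decomposition of the information from \cite{DPLB}. (b) Reductions from lattice problems cover particular periodic distributions and links \cite{BRST,SZB,GVV}, reductions from planted clique cover many sparse models \cite{BBH}, and further reductions from Gaussian sources appear in \cite{LBP}. Subspace recovery is known to be hard in the worst case \cite{HM}.

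Several of our tools are borrowed. Embedding sparse parities in Gaussian space goes back to \cite{KK}. Turning a sparse modular secret into a randomly rotated periodic Gaussian is due to \cite{GVV}, and rejection sampling is used in this way in \cite{BBH,BRST}. Smoothed Fisher information was used for finite-sample location estimation in \cite{GLPV}. Our deconvolution runs the Polchinski equation \cite{BBD} backward to finite order, and controls the expansion by a leave-one-out argument of the kind used in \cite{EK,MWCC}.

\paragraph{Organization.}
Section~\ref{sec:model} states the models and the two lower bounds. The reduction is described in Section~\ref{sec:reduction} and analyzed in Section~\ref{sec:theory}. Section~\ref{sec:examples} treats two examples, and Section~\ref{sec:discussion} lists limitations. Proofs of the theorems and lemmas are in the Appendix.

\section{Regression model and computational limits}
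\label{sec:model}

All limits are taken as $d\to\infty$. We put $B=\log d$ and call a quantity \emph{negligible} if it is $d^{-\omega(1)}$. The standard normal density, in any dimension, is $\varphi$, and $\varphi_\sigma$ is the density of $N(0,\sigma^2)$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the norm of $L^2(\varphi)$. The monic Hermite polynomials are $\He_l$, and $g^{\le D}$ is the projection of $g$ on polynomials of degree at most $D$.

\begin{definition}
An estimator is \emph{efficient} if it is computed by Boolean circuits of size $d^{O(1)}$ from the data rounded to polynomially many bits. The circuits may depend on the model.
\end{definition}

Lower bounds for such estimators also apply to randomized polynomial-time algorithms.

Let $S$ be a uniformly random $k$-subset of $[m]$ and let $q$ be a power of two. A \emph{noisy parity example} is a pair $(a,b)$ with $a$ uniform on $\Z_q^m$. With probability $1/2$ the label is $b=\sum_{j\in S}a_j$, and otherwise $b$ is uniform on $\Z_q$.

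\begin{assumption}[Sparse parities]
\label{ass:parity}
For every $c$ there is $k$ such that, for all large $m$, no circuit of size $m^c$ recovers $S$ from independent examples with probability $1/2$. In the \emph{binary form} this is required for $q=2$. In the \emph{modular form} it is required for all powers of two $2\le q\le m^c$.
\end{assumption}

The binary form is the nonuniform version of the usual conjecture on learning sparse parities with noise, for which the best algorithms take time $m^{\Omega(k)}$ \cite{Valiant}. The modular form is stronger and less studied. It is a noisy, many-sample relative of planted $k$-SUM \cite{ASSVV}.

We first consider a general model. The direction $v$ is uniform on the unit sphere of $\R^d$. Given $v$, the vectors $X_1,\dots,X_n$ are independent and
\begin{equation}
\label{eq:model}
X_i\ \text{ has density }\ \{1+g_i(v^\top x)\}\varphi(x),
\end{equation}
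where the known functions $g_i\ge-1$ satisfy $\int g_i\varphi=0$. A Gaussian single-index model takes this form once we condition on the responses. Equal $g_i$ give non-Gaussian component analysis.

\begin{assumption}[Weak signal]
\label{ass:weak}
There are constants $\eps\in(0,1)$ and $C\ge1$ such that $n\le d^C$ and each $g_i$ is bounded by $d^C$ and $d^C$-Lipschitz. At most $d^{1-\eps}$ indices are declared \emph{exceptional}. The other indices, called \emph{regular}, satisfy
\[
\sum_{i\text{ regular}}\|g_i^{\le D}\|^2\le d^{1-\eps},\qquad D=d^{\eps},
\]
and they all satisfy (A) or all satisfy (B):
\begin{enumerate}
\item[(A)] the total variation of $g_i$ on $[-B,B]$ is at most $d^{-\eps}$;
\item[(B)] $g_i\ge-d^{-\eps}$ on $[-B,B]$, and $\int_{-B}^B|g_i(z)|\,dz\le d^{-\eps}$.
\end{enumerate}
\end{assumption}

\begin{theorem}[High-degree information is unusable]
\label{thm:general}
Let Assumption~\ref{ass:weak} hold. Suppose that Assumption~\ref{ass:parity} holds in binary form in case (A), or in modular form in case (B). Then $\widehat v^\top v\to0$ in probability for the direction $\widehat v$ of every efficient estimator.
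\end{theorem}

Theorem~\ref{thm:general} requires no moment matching and no periodicity. It places no bound on $\sum_i\|g_i\|^2$ beyond a polynomial one, and case (B) allows spikes of any polynomial height.

For regression, let $Y_i=X_i^\top\beta+\zeta_i$, where the $X_i\sim N(0,I_d)$ and $\zeta_i\sim p$ are all independent. Put $p_r=p*\varphi_r$ and $I(r)=\int(p_r')^2/p_r$. The density $p$ may depend on $d$.

\begin{theorem}[Computational Cram\'er--Rao bound]
\label{thm:CR}
Let $p$ be unimodal with mode $0$. Suppose that $n$, $r$, $1/r$, $\sup p$, $\E|\zeta_1|$ and the Lipschitz constant of $p$ are $d^{O(1)}$, and that for a constant $\eps\in(0,1)$,
\[
nr^2I(r)\le d^{1-\eps}.
\]
Let $\beta$ be uniform on the sphere of radius $rd^{\eps/8}$. Under the modular form of Assumption~\ref{ass:parity}, every efficient estimator satisfies
\[
\PP(|\widehat\beta-\beta|\le r)\to0 .
\]
If $p(0)\le(1+d^{-\eps})p_r(0)$, the binary form suffices.
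\end{theorem}

Theorem~\ref{thm:CR} needs neither symmetry nor log-concavity. In particular, it covers every Gaussian scale mixture whose variances lie between $d^{-C}$ and $d^C$.

\section{Reduction from sparse parities}
\label{sec:reduction}

The reduction first places the secret in a small component of $v$, and then generates the sample. Fix $k$, and set
\begin{equation}
\label{eq:param}
m=\lfloor d/2\rfloor,\quad \eta=d^{-\eps},\quad K=kL,\quad t=d^{-\eps/(4K)},
\end{equation}
where $L$ is a fixed even integer with $\eps L\ge3C+10$. Take $q=2$ in case (A). In case (B), let $q$ be the least power of two above $d^{2C+3}$. Implied constants may depend on $\eps$, $C$ and $k$.

\subsection{Hiding the secret}
\label{sec:hide}

Draw a provisional $v$, and draw the exceptional observations from \eqref{eq:model}. Let $E$ be the orthogonal complement of their span. Write $v=v_0+v_E$ with $v_E\in E$ and $v_0\perp E$. Draw $e\sim N(0,tI_E/\dim E)$, put $h=v_E+e$, and decompose
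\[
v=v_*+\omega v_S ,
\]
where $\omega v_S$ is the projection of $v$ on $E\cap h^\perp$, $|v_S|=1$ and $\omega\ge0$.

The likelihood of the exceptional observations depends on $v$ only through $v_0$. Hence, given these observations and $(v_0,h,v_*,\omega)$, the vector $v_S$ is uniform on the unit sphere of $E\cap h^\perp$. Discard it, draw a uniform orthonormal frame $R_1,\dots,R_m$ in $E\cap h^\perp$, and redefine
\[
v_S=k^{-1/2}\sum_{j\in S}R_j,\qquad v=v_*+\omega v_S,\qquad e=v_0+h-v .
\]
This leaves the joint law of $v$, $e$ and the exceptional observations unchanged. The reduction no longer knows $v$, but it knows the noisy copy $v+e=v_0+h$.

With probability $1-o(1)$,
\begin{equation}
\label{eq:omega}
\sqrt t/2\le\omega\le2\sqrt t .
\end{equation}
If this fails, the output is arbitrary. Put $\rho=|v_*|$ and $\lambda=\omega/\sqrt k$. In the orthonormal coordinates $x_0=v_*^\top x/\rho$ and $x_j=R_j^\top x$, the index is
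\[
z=v^\top x=\rho x_0+\lambda\sum_{j\in S}x_j .
\]

\subsection{Generating the sample}
\label{sec:generate}

Fix a regular index and drop it from the notation. Let $\chi$ be a smooth cutoff with values in $[0,1]$ and bounded derivatives, equal to $1$ on $[-B+1,B-1]$ and supported in $[-B,B]$. Put $g^\circ=\chi g$. From now on we replace $g$ by $g^\circ-\int g^\circ\varphi$, which is a negligible change in $L^2(\varphi)$.

We have $\int e^{\mathrm ijz}\He_l\varphi=(\mathrm ij)^le^{-j^2/2}$. Inverting a Vandermonde matrix gives a real trigonometric polynomial $\ell$ of degree at most $K$ with the same Hermite coefficients as $g$ in degrees $0,\dots,K-1$, and with
\begin{equation}
\label{eq:ell}
\sup|\ell|=O(\|g^{\le K}\|)=O(\eta).
\end{equation}
Put $f=g-\ell$. Then $1+2\ell$ and $1+2f$ are both at least $1/2$, and they are densities relative to $\varphi$ whose average is $1+g$. We simulate them separately.

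\emph{The smooth part.} Write $1+2\ell$ as a constant times $1+T$, where $T$ has mean zero on the circle $\TT=\R/2\pi\Z$. A \emph{phase observation} is a pair $(X,\theta)$ with
\begin{equation}
\label{eq:phase}
X\sim N(0,I_d),\qquad \theta=v^\top X+\xi\in\TT,
\end{equation}
where $\xi$ is independent of $X$ and has density $1+2KT(-\xi)$ relative to the uniform law. Accept it with probability $\frac12(1+K^{-1}\sum_{j=1}^K\cos j\theta)$. Given $X$, the acceptance probability is $\frac12\{1+T(v^\top X)\}$. An accepted $X$ thus has density $(1+2\ell)\varphi$, and $\lceil B^2\rceil$ trials suffice except with negligible probability. Lemma~\ref{lem:deconv} below produces all phase observations jointly from $v+e$.

\emph{The rough part.} Expand $f=\sum_{l\ge K}c_l\He_l$, and put $f_j=\sum_{l\ge K}c_l\He_{l-j}$ for $0\le j\le K$. The vectors $w_j=v-R_j/\lambda$, $j\in S$, are orthogonal to $v$. Let $W$ be their span. Define
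\begin{equation}
\label{eq:Phi}
\Phi=f(z)+\cR,\qquad
\cR=\sum_{\emptyset\ne J\subseteq S}(-1)^{|J|}f_{L|J|}(z)H_J(x),\qquad
H_J=\varphi^{-1}\prod_{j\in J}\partial_{w_j}^L\varphi .
\end{equation}
We generate $(1+2\Phi)\varphi$ in place of $(1+2f)\varphi$. The correction $\cR$ makes this possible from parity examples, and it is undetectable because $W$ is a random subspace. Algorithm~\ref{alg} collects the steps.

\begin{algorithm}[ht]
\caption{From noisy parities to model \eqref{eq:model}}\label{alg}
\begin{algorithmic}[1]
\Require Noisy parity examples with secret $S$;
\Ensure Observations $X_1,\dots,X_n$;
\State Draw the exceptional observations, $v_0+h$, $v_*$, $\omega$ and $R_1,\dots,R_m$;
\State Use Lemma~\ref{lem:deconv} to draw $\lceil B^2\rceil$ phase observations for each regular index;
\For{each regular index $i$}
\State With probability $1/2$, let $X_i$ be its first accepted phase covariate;
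\State Otherwise, generate $X_i$ from fresh examples by Lemma~\ref{lem:channel};
\EndFor
\end{algorithmic}
\end{algorithm}

\section{Theory}
\label{sec:theory}

We analyze the two simulators first, and then the law of the whole sample. No hardness assumption is used in this section.

\subsection{Accuracy of the simulators}

\begin{lemma}[Deconvolution]
\label{lem:deconv}
Let $N=d^{O(1)}$ and $0<t,\kappa\le d^{-c}$ for a constant $c>0$. Let $\pi_1,\dots,\pi_N$ be densities relative to the uniform law on $\TT$ that are trigonometric polynomials of bounded degree. Suppose that $\alpha_i=\sup|\pi_i-1|$ satisfy
\[
\max_i\alpha_i\le\kappa,\qquad\sum_i\alpha_i^2\le\kappa^2d .
\]
There is a random pair $(X,\xi')\in\R^{N\times d}\times\TT^N$ with the following property. If $e\sim N(0,tI_d/d)$ is independent of it and $\xi=\xi'+Xe$, then the law of $(X,\xi,e)$ is within $o(1)$ in total variation of a law under which:
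\begin{enumerate}
\item[(i)] $X$ is a standard Gaussian matrix, and $\xi\sim\bigotimes_i\pi_i$ is independent of $X$;
\item[(ii)] given $(X,\xi)$, the vector $e$ has a density $\varrho$ relative to $N(0,tI_d/d)$ whose second moment under that Gaussian law is at most $\exp(\kappa^2d)$.
\end{enumerate}
\end{lemma}

We apply Lemma~\ref{lem:deconv} in the space $E$ with $\kappa=d^{-\eps/3}$, and complete the rows of $X$ with independent Gaussian coordinates. Its hypotheses follow from \eqref{eq:ell} and Assumption~\ref{ass:weak}. The reduction outputs $\theta=X(v+e)+\xi'$. This equals $Xv+\xi$, as \eqref{eq:phase} requires.

In the next two lemmas we assume \eqref{eq:omega}. The operator $\E_j$ integrates out $x_j$ against $\varphi$.

\begin{lemma}[Correction term]
\label{lem:correction}
We have $\E_j\Phi=0$ for all $j\in S$. For fixed $z$, the function $\cR$ is a polynomial in the projection of $x$ on $W$, orthogonal to all polynomials of degree below $L$. There are deterministic numbers $b_i$ with $\|\cR_i\|\le b_i$ and $8\sum_ib_i^2\le d^{1-\eps/2}$.
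\end{lemma}

\begin{lemma}[Parity channel]
\label{lem:channel}
There is a randomized map from $\lceil B^2\rceil$ examples to $\R^d$ whose output density is within $o(1/n)$ of $(1+2\Phi)\varphi$ in $L^1$. The map does not depend on $S$ and treats the $m$ coordinates symmetrically. The error bound is uniform over the regular indices and the variables of Section~\ref{sec:hide}.
\end{lemma}

The function $1+2\Phi$ may be negative far in the tails. This is harmless, since it serves only as an $L^1$ approximation.

\subsection{Correctness of the reduction}

\begin{theorem}
\label{thm:reduction}
Let Assumption~\ref{ass:weak} hold and fix $S$. The law of $(v,X_1,\dots,X_n)$ under Algorithm~\ref{alg} is within $o(1)$ of model \eqref{eq:model} in total variation. Moreover, for every unit vector $\widehat v$ that is a measurable function of $X_1,\dots,X_n$, with probability $1-o(1)$,
\begin{equation}
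\label{eq:transfer}
|\widehat v^\top v_S-\omega\,\widehat v^\top v|\le2d^{-\eps/10}.
\end{equation}
\end{theorem}

The second statement matters because the reduction already knows most of $v$. It says that an estimator cannot correlate with the known part alone. Since $\omega\gg d^{-\eps/10}$, constant correlation with $v$ forces a visible correlation with the secret.

\section{Examples}
\label{sec:examples}

In both examples $d\le n\le d^{O(1)}$, the scale $\sigma$ satisfies $d^{-O(1)}\le\sigma\le1/2$, and $\eps\in(0,1)$ is a constant.

\subsection{Heteroscedastic and planted regression}

Let $p=(1-\alpha)\varphi+\alpha\varphi_\sigma$, and let $n_0=\alpha n$ be the expected number of precise responses.

\begin{corollary}
\label{cor:planted}
Suppose that $n_0\le d^{3/4-2\eps}n^{1/4}$. Under the modular form of Assumption~\ref{ass:parity}, no efficient estimator attains error $d^{-\eps}\sqrt{d/n}$ with probability bounded away from zero uniformly over $|\beta|\le1$. If $\sigma\ge\alpha d^{2\eps}$, the binary form suffices.
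\end{corollary}

\begin{proof}
Take $r=d^{-\eps}\sqrt{d/n}$, and note that $\alpha\le d^{-2\eps}$. Since $\int(\varphi_a')^2/\varphi_b\le b/a^3$ for $a\le b$, we have $I(r)=O(1+\alpha^2/r^3)$. Therefore
\[
nr^2I(r)=O\big(d^{1-2\eps}+n_0^2d^{\eps}/\sqrt{nd}\big)=O(d^{1-2\eps}).
\]
Also $p(0)/p_r(0)\le(1+2\alpha/\sigma)\sqrt{1+r^2}$. Now apply Theorem~\ref{thm:CR}.
\end{proof}

The first conclusion extends to $\sigma=0$, the i.i.d.\ planted regression model of \cite{CS}, when the responses are recorded to $O(\log d)$ bits. Indeed, noise of a small enough inverse polynomial size changes none of the rounded responses, with probability $1-o(1)$. The threshold is correct up to the factor $d^{2\eps}$, because the estimator of \cite{CS} recovers $\beta$ in the planted model once $n_0$ exceeds $d^{3/4}n^{1/4}$ by a polylogarithmic factor.

\subsection{A hyperplane among Gaussian outliers}

Let $X_1,\dots,X_n$ be drawn from $(1-\alpha)N(0,I_d)+\alpha N\{0,I_d-(1-\sigma^2)vv^\top\}$. This is a noisy version of the haystack model of \cite{LMTZ} in codimension one.

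\begin{corollary}
Suppose that $n\alpha^2\le d^{1-\eps}$. Under the modular form of Assumption~\ref{ass:parity}, every efficient estimator has vanishing correlation with $v$. If $\sigma\ge\alpha d^{\eps/2}$, the binary form suffices.
\end{corollary}

\begin{proof}
Here $g=\alpha(\varphi_\sigma/\varphi-1)$ and $\alpha\le d^{-\eps/2}$. The odd Hermite coefficients vanish, and $\int\He_{2j}\varphi_\sigma=(2j-1)!!\,(\sigma^2-1)^j$. Hence $\|g^{\le D}\|^2\le\alpha^2D$. Moreover $g\ge-\alpha$, $\int_{-B}^B|g|=O(\alpha B)$, and the total variation of $g$ is at most $2\alpha/\sigma$. Apply Theorem~\ref{thm:general} with $\eps/3$ in place of $\eps$.
\end{proof}

In the other direction, the sample covariance has operator-norm error $O_P(\sqrt{d/n})$, and the population eigengap is of order $\alpha$. The last eigenvector is therefore consistent when $n\alpha^2/d\to\infty$.

\section{Discussion}
\label{sec:discussion}

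Under a sparse parity assumption, the accuracy of efficient regression is limited by the Fisher information of the smoothed error law, however informative the unsmoothed law may be.

Some limitations remain. The bounds lose factors $d^\eps$, so they identify exponents and not constants. They allow any polynomial precision, but do not cover exactly noiseless responses given to polynomially many bits. The reduction is nonuniform, because the cost of sampling in Lemma~\ref{lem:deconv} grows with $k$, and tall spikes need the modular assumption. Finally, for links of generative exponent above two, the conjectured threshold \cite{DPLB} is higher than the one proved in Theorem~\ref{thm:general}.

\appendix

\section{Proof of Lemma \ref{lem:deconv}}

Let $U=X/\sqrt d$ have rows $u_i$. For a function $F$ on $\TT^N$, the symbols $\nabla F$, $\Delta F$ and $\partial_VF$ denote derivatives of $x\mapsto F(\xi+Ux)$ at $x=0\in\R^d$. Put $\psi_i=\log\pi_i$. For each fixed $j\ge1$ and all $y$,
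\begin{equation}
\label{eq:psi}
|\psi_i^{(j)}(y)|=O(\alpha_i),\qquad \E_{\xi_i\sim\pi_i}\psi_i^{(j)}(\xi_i+y)=O(\alpha_i^2).
\end{equation}
The first bound holds because the degree is bounded. The second holds because $\psi_i^{(j)}$ has mean zero under the uniform law.

\emph{Step 1: an approximate backward flow.} Fix $M$ with $t^Md\to0$. Define
\[
F_0=\sum_i\psi_i(\xi_i),\qquad
(l+1)F_{l+1}=-\tfrac12\Delta F_l-\tfrac12\sum_{a+b=l}\nabla F_a^\top\nabla F_b ,
\]
and $F^s=\sum_{l\le M}s^lF_l$. Then
\begin{equation}
\label{eq:rem}
\mathcal E^s:=\partial_sF^s+\tfrac12\Delta F^s+\tfrac12|\nabla F^s|^2
=\tfrac12s^M\Delta F_M+\tfrac12\sum_{\substack{a,b\le M\\a+b\ge M}}s^{a+b}\nabla F_a^\top\nabla F_b .
\end{equation}

We define vector fields called \emph{trees}. A \emph{leaf} is $\sqrt d$ times a standard basis vector. Leaves are trees, and if $V_1,\dots,V_j$ are trees, with $j\ge0$, then so is
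\[
[V_1,\dots,V_j](\xi)=\sum_i\psi_i^{(j+1)}(\xi_i)\prod_{a\le j}\{u_i^\top V_a(\xi)\}\,u_i .
\]
The size of a tree is its number of brackets and leaves. By the product rule, the derivative of a non-leaf tree along a tree is a sum of non-leaf trees, one for each bracket. Also $\nabla F_0=[\,]$, the operator $\Delta$ is the average of $\partial_V^2$ over the $d$ leaves, and
\[
\nabla(\nabla F_a^\top\nabla F_b)=\partial_{\nabla F_a}\nabla F_b+\partial_{\nabla F_b}\nabla F_a .
\]
By induction, for $l\le M$, both $\nabla F_l$ and its derivative along a leaf are linear combinations of non-leaf trees of size at most a constant $M'$. The sum of the absolute coefficients is $O(1)$.

Let $\mathcal T$ be the set of the $d^{O(1)}$ trees of size at most $M'$. Since $\Delta F_M$ is the average of $V^\top\partial_V\nabla F_M$ over leaves, \eqref{eq:rem} gives, for $s\le t$,
\begin{equation}
\label{eq:small}
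\mathcal E^s(\xi)=O(t^Md)=o(1)\quad\text{if }|V(\xi)|\le\sqrt d\text{ for all }V\in\mathcal T.
\end{equation}

\emph{Step 2: clipped trees.} Let $(X,\xi)$ have the law in (i). Let $\mathsf c$ be a smooth function that equals the identity on $[-B,B]$ and has $|\mathsf c|\le2B$ and $|\mathsf c'|,|\mathsf c''|\le1$. For $j\le M'$ and vectors $x,y_1,\dots,y_j\in\R^d$, put
\[
A_j(x,y_1,\dots,y_j)=\sum_i\psi_i^{(j+1)}(\xi_i+u_i^\top x)\prod_{a\le j}\mathsf c(u_i^\top y_a)\,u_i .
\]
A superscript $(i)$ will mean that the $i$th term is omitted from every such sum. Put $\kappa'=\kappa B^{M'+3}=o(1)$. Let $\mathcal A$ be the event that $\max_i|u_i|\le2$ and that all $A_j$ and $A_j^{(i)}$ are $\kappa'$-Lipschitz and bounded by $\kappa'\sqrt d$ on arguments of norm at most $\sqrt d$. We claim that $\PP(\mathcal A)\to1$.

Fix the arguments and two unit vectors $a,a'$. A partial Jacobian of $A_j$, evaluated at $(a,a')$, is a sum of independent terms $\gamma_i(u_i^\top a)(u_i^\top a')$. By \eqref{eq:psi}, $|\gamma_i|=O(\alpha_iB^j)$ and $\E(\gamma_i\mid u_i)=O(\alpha_i^2B^j)$. The sum thus has mean $O(\kappa^2B^j)$, and its terms have sub-exponential norms $O(\alpha_iB^j/d)$. By Bernstein's inequality it is $O(\kappa B^{j+2})$, except with probability $2\exp(-dB^2)$.

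When $\max_i|u_i|\le2$, the sum is $d^{O(1)}$-Lipschitz in all parameters. A union bound over a net of size $\exp\{O(dB)\}$ therefore gives the Lipschitz constant $O(\kappa B^{j+2})$, and likewise with one index omitted. For the norm, note that $A_j$ vanishes at the origin if $j\ge1$, that $\E|A_0(0)|^2=O(\kappa^2d)$, and that each term of $A_0(0)$ is $O(\kappa)$. This proves the claim.

Define the clipped tree $\widetilde V(x)$ by the same recursion as $V$, with each bracket replaced by $A_j$, and with $x$ first projected on the ball of radius $\sqrt d$. On $\mathcal A$, induction on the size shows that for non-leaf $V\in\mathcal T$,
\begin{equation}
\label{eq:clip}
|\widetilde V|,\,|\widetilde V^{(i)}|\le\kappa'\sqrt d,\qquad
\widetilde V,\,\widetilde V^{(i)}\text{ are $1$-Lipschitz},\qquad
|\widetilde V-\widetilde V^{(i)}|\le1 .
\end{equation}
For the last bound, the omitted term is $O(\kappa B^{M'})$, and the changes in the arguments contribute $O(\kappa')$.

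\emph{Step 3: two path laws.} Let $\mu_s(x)$ be the expansion of $\nabla F^s$ with every tree clipped. For fixed $(X,\xi)$ it is bounded and Lipschitz. Let $G$ and $G'$ be independent Brownian motions in $\R^d$, and solve
\[
dx_s=\mu_s(x_s)\,ds+dG_s,\qquad x_0=0,\qquad s\le t .
\]
Put $\xi'=\xi+Ux_t$. Consider triples made of a matrix, a starting point in $\TT^N$ and a path in $\R^d$. Let $\mathsf Q$ be the law of $(X,\xi,x)$ and $\mathsf Q'$ the law of $(X,\xi'-UG'_t,G')$. Both triples have the endpoint $\xi'$ in $\TT^N$.

Let $\mathcal G$ be the set of triples $(X,\xi,x)$ such that, for all $s\le t$, $V\in\mathcal T$ and $i$,
\[
|x_s|\le\sqrt d,\qquad|V(\xi+Ux_s)|\le\sqrt d,\qquad|u_i^\top V(\xi+Ux_s)|\le B .
\]
We claim that $\mathsf Q(\mathcal G)\to1$ and $\mathsf Q'(\mathcal G)\to1$.

The two triples visit the points $\xi+Uy_s$, with $y_s=x_s$ and $y_s=x_t-G'_t+G'_s$ respectively. Let $y^{(i)}$ be obtained from the drift $\mu^{(i)}$ and the same Brownian motions. On $\mathcal A$, Gronwall's inequality and \eqref{eq:clip} give $|y_s-y_s^{(i)}|=O(t)$. Hence
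\[
u_i^\top\widetilde V(y_s)=u_i^\top\widetilde V^{(i)}(y_s^{(i)})+O(1).
\]
The vector $\widetilde V^{(i)}(y_s^{(i)})$ is independent of $u_i$. When its norm is at most $\sqrt d$, the first term on the right is conditionally a centered normal variable of variance at most one. It exceeds $B/2$ in absolute value with negligible probability.

Take a union bound over $i$, $V$ and a time grid of mesh $d^{-2}$. With probability $1-o(1)$, the paths $y$ and $G'$ stay in the ball of radius $\sqrt d$ and move by at most one between grid times. Then $|u_i^\top\widetilde V(y_s)|\le B$ throughout. By induction on the size no clipping occurs, so $\widetilde V(y_s)=V(\xi+Uy_s)$. This proves the claim.

\emph{Step 4: comparison.} Let $\mathsf W$ be the law under which $X$ is Gaussian, $\xi$ is uniform and $x$ is Brownian motion, all independent. By Girsanov's theorem,
\[
\log\frac{d\mathsf Q}{d\mathsf W}=F_0(\xi)+\int_0^t\mu_s^\top dx_s-\frac12\int_0^t|\mu_s|^2ds .
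\]
On $\mathcal G$ we have $\mu_s(x_s)=\nabla F^s(\xi+Ux_s)$ for all $s$. By the locality of stochastic integrals, It\^o's formula and \eqref{eq:small}, almost surely on $\mathcal G$,
\[
\log\frac{d\mathsf Q}{d\mathsf W}=F^t(\xi')-\int_0^t\mathcal E^s(\xi+Ux_s)\,ds=F^t(\xi')+o(1).
\]
Given $(X,\xi')$, the path is a Brownian motion under both $\mathsf W$ and $\mathsf Q'$. The conditional laws under $\mathsf Q$ and $\mathsf Q'$ are thus proportional on $\mathcal G$, up to a uniform factor $1+o(1)$. The two laws also share the marginal of $(X,\xi')$. Their total variation distance is therefore at most $\mathsf Q(\mathcal G^c)+\mathsf Q'(\mathcal G^c)+o(1)=o(1)$.

Let $e$ be $-d^{-1/2}$ times the final value of the path, so that the starting point is $\xi'+Xe$. Under $\mathsf Q'$, the vector $e$ is $N(0,tI_d/d)$ and independent of $(X,\xi')$. Under $\mathsf Q$, property (i) holds. Given $(X,\xi)\in\mathcal A$, the drift is $O(\kappa'\sqrt d)$, so the Girsanov density has second moment at most $\exp\{O(t\kappa'^2d)\}\le\exp(\kappa^2d)$. Jensen's inequality passes this bound to $e$. Off $\mathcal A$, redefine $e$ as an independent Gaussian vector, at a cost $o(1)$ in total variation. This gives (ii). \qed

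\section{Proofs of Lemmas \ref{lem:correction} and \ref{lem:channel}}

\begin{proof}[Proof of Lemma \ref{lem:correction}]
We have $(f_j\varphi)'=-f_{j-1}\varphi$. Since $L$ is even and $w_j\perp v$, formula \eqref{eq:Phi} is the expansion of
\[
\Phi\varphi=\prod_{j\in S}\big(\partial_v^L-\partial_{w_j}^L\big)\{f_K(z)\varphi\}.
\]
The $j$th factor is divisible by $\partial_v-\partial_{w_j}=\lambda^{-1}\partial/\partial x_j$. Hence $\E_j\Phi=0$.

Each $H_J$ is a Hermite polynomial on $W$ of pure degree $L|J|$, which gives the orthogonality. Since $|w_j|\le1/\lambda$, we have $\|H_J\|^2=O(\lambda^{-2K})=O(d^{\eps/4})$. For $L\le j\le K\le l$ we have $(l-j)!/l!=O(l^{-L})$. Together with \eqref{eq:ell}, this yields
\[
\|f_j\|^2=O\big(\|f^{\le D}\|^2+D^{-L}\|f\|^2\big)=O\big(\|g^{\le D}\|^2+d^{2C-\eps L}\big).
\]
Under $\varphi$, the index $z$ is independent of the projection on $W$. We may therefore choose the $b_i$ with $\sum_ib_i^2=O\{d^{\eps/4}(d^{1-\eps}+1)\}=o(d^{1-\eps/2})$.
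\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:channel}]
We generate $x_0,\dots,x_m$ and fill the remaining coordinates with independent standard normal variables. Put $\Pi=\prod_{j\in S}(1-\E_j)$. If $F$ is the Fourier transform of a finite complex measure, let $\|F\|_A$ be the total mass of that measure. This norm is submultiplicative and does not increase under composition with a linear map. In one variable, $\|F\|_A^2=O\{\int F^2+(F')^2\}$.

\emph{Step 1: a binary channel.} Let $F(x_0,x_S)$ be real and symmetric in $x_S$, with $\|F\|_A$ below a small constant depending on $k$. We generate $(1+\Pi F)\varphi$.

The function $F$ is an integral of products of one-variable sinusoids, and $\Pi$ centers each factor indexed by $S$. After symmetrizing in $x_S$, apply the polarization identity
\[
\mathrm{Sym}(u_1\otimes\dots\otimes u_k)=\frac1{2^kk!}\sum_{s\in\{\pm1\}^k}s_1\cdots s_k\Big(\sum_js_ju_j\Big)^{\otimes k}.
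\]
This writes $\Pi F$ as a probability mixture of functions $\psi(x_0)\prod_{j\in S}u(x_j)$, with $|\psi|\le1/2$, $|u|\le1$ and $\int u\varphi=0$. Draw one such pair $(\psi,u)$.

Reduce an example modulo $2$ and encode it by signs, so that $\E(b\mid a)=\frac12\prod_{j\in S}a_j$. Draw $x_0\sim\varphi$ and $x_j\sim(1+a_ju)\varphi$ for $j\in[m]$, independently. Accept with probability $\frac12+b\psi(x_0)$. Since
\[
\E_{a,b}\Big[\{1+2b\psi(x_0)\}\prod_{j\le m}\{1+a_ju(x_j)\}\Big]=1+\psi(x_0)\prod_{j\in S}u(x_j),
\]
acceptance has probability $1/2$ and gives the required density. All $\lceil B^2\rceil$ trials fail with negligible probability.

\emph{Step 2: a modular channel.} Let $\psi\ge-1/2$ be $d^{C+2}$-Lipschitz, with period $P\in[\lambda/B,2\lambda/B]$ and mean zero over a period. In case (B) we generate $\{1+\psi(z)\}\varphi$ as follows. Draw $x_j$ from $\varphi$ conditioned on $\lambda x_j/P\in[a_j/q,(a_j+1)/q)$ modulo $1$. Draw $x_0$ from the density proportional to $\{1+2\psi(\rho x_0+Pb/q)\}\varphi(x_0)$.

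By Poisson summation, a normal variable with standard deviation at least $B/2$ is uniform modulo $1$, up to a negligible relative error in its density. So, up to negligible errors, $x_1,\dots,x_m$ are independent standard normal variables and the last normalizing constant is one. For a correct label, $Pb/q=\lambda\sum_{j\in S}x_j+O(1/q)$ modulo $P$. For a uniform label, the average of $\psi(\rho x_0+Pb/q)$ is $O(d^{C+2}/q)$. The output is thus within $O(d^{C+2}/q)=o(1/n)$ of $\{1+\psi(z)\}\varphi$.

\emph{Step 3: decomposition of $f$.} In case (A), the function $g^\circ$ has supremum and total variation $O(\eta)$. Its Fourier transform at $\gamma$ is therefore $O\{\eta\min(B,1/|\gamma|)\}$. The frequencies above $d^{2C+3}$ contribute $O(\eta)$ to $\|g^\circ\|_A$, by the Lipschitz bound and the Cauchy--Schwarz inequality. Hence $\|f\|_A=O(\eta B)$, and we set $f^{\rm per}=0$.

In case (B), put $P_0=\lambda/B$. Fix a smooth probability density $\varpi$ supported in $[1,2]$, with mean $\bar s$. For $s\in[1,2]$, the function
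\[
\psi_s(z)=\frac1{\bar s}\Big\{s\sum_{j\in\Z}g^\circ(z+jsP_0)-\frac1{P_0}\int g^\circ\Big\}
\]
has period $sP_0$ and mean zero. It is $O(d^{C+1})$-Lipschitz and at least $-O(\eta B/P_0)=-o(1)$. Put $f^{\rm per}=\int\psi_s\varpi(s)\,ds$. Separating the term $j=0$ gives
\[
f^{\rm per}=g^\circ+\frac1{\bar sP_0}\{\mathcal K(\cdot/P_0)-1\}*g^\circ,\qquad
\mathcal K(y)=\frac1{|y|}\sum_{j\ge1}\Omega\Big(\frac j{|y|}\Big),
\]
where $\Omega(u)=u^{-2}\varpi(1/u)$ is smooth, supported in $[1/2,1]$, and has integral one. The function $\mathcal K$ vanishes near zero, and Poisson summation shows that $\mathcal K-1$ is a Schwartz function. Since $\int|g^\circ|\le\eta$, in both cases
\begin{equation}
\label{eq:fA}
\|f-f^{\rm per}\|_A=O(\eta B/\lambda)=o(1).
\end{equation}

\emph{Step 4: the correction.} For $1\le j\le K$, the function $f_{j-1}$ has Gaussian mean zero, so
\[
f_j(z)\varphi(z)=\int_z^\infty f_{j-1}\varphi=-\int_{-\infty}^zf_{j-1}\varphi .
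\]
Use the first form for $z\ge0$ and the second for $z<0$. As $\int|g^\circ|=O(\eta B)$ and $\sup|f-g^\circ|=O(\eta)$, induction gives $\sup|f_j|=O(\eta B)$. The identity $f_j'=zf_j-f_{j-1}$ then gives $\|\chi f_j\|_A\le\eta B^{O(1)}$ for $j\ge2$. Also, $H_J\prod_{j\in S\cup\{0\}}\chi(x_j)$ has $A$-norm at most $\lambda^{-K}B^{O(1)}$, and $\lambda^{-K}=O(d^{\eps/8})$. With \eqref{eq:fA}, the function
\[
F=(f-f^{\rm per})(z)+\cR\,\chi(z)\prod_{j\in S\cup\{0\}}\chi(x_j)
\]
satisfies $\|F\|_A=o(1)$. It is symmetric in $x_S$, and its form does not depend on $S$.

The difference $\Phi-f^{\rm per}-F$ is negligible in $L^1(\varphi)$. So is $\E_jf^{\rm per}$ for $j\in S$, by the near uniformity used in Step 2. Since $\Pi\Phi=\Phi$, we conclude that $\Phi=f^{\rm per}+\Pi F$ up to a negligible error in $L^1(\varphi)$. With probability $1/2$ apply Step 1 to $4F$. Otherwise apply Step 2 to $4\psi_s$ with $s\sim\varpi$ in case (B), or output a standard Gaussian vector in case (A).
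\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
The direction $v$ and the exceptional observations have the correct joint law. Write the matrix of these observations as $\mathbf zv^\top+\mathbf G$, where the rows of $\mathbf G$ are standard Gaussian in $v^\perp$. With probability $1-o(1)$, the entries of $\mathbf z$ are at most $B$ in absolute value and $\mathbf G\mathbf G^\top\succeq(d/4)I$. In that event
\begin{equation}
\label{eq:v0}
|v_0|^2=\mathbf z^\top(\mathbf z\mathbf z^\top+\mathbf G\mathbf G^\top)^{-1}\mathbf z\le4B^2d^{-\eps}.
\end{equation}
Condition on $v$, on exceptional observations satisfying \eqref{eq:v0}, and on the coins that choose between the two simulators.

Let $\Theta=(e,R_1,\dots,R_m)$, and let $\nu$ be its conditional law. This law is invariant under the orthogonal group of $E_0=E\cap v^\perp$. Every unit vector of $W$ lies within $2|v_0|$ of $E_0$. Indeed, it is the projection on $v^\perp$ of a vector of $E$ with norm at most $2$. Its component outside $E_0$ is along the unit vector of $\mathrm{span}(v_0,v_E)$ orthogonal to $v$, and the projection of that unit vector on $E$ has norm $|v_0|$.

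For independent $\Theta,\Theta'\sim\nu$, let $\Gamma$ be the largest inner product between unit vectors of $W$ and $W'$. Concentration on the sphere of $E_0$ and \eqref{eq:v0} give, for a constant $c>0$,
\begin{equation}
\label{eq:overlap}
(\nu\otimes\nu)(\Gamma>d^{-\eps/10})\le\exp(-cd^{1-\eps/5}).
\end{equation}

We make two replacements, each at a cost $o(1)$ in $L^1$. First, replace the law of the phase observations and $e$ by the comparison law of Lemma~\ref{lem:deconv}. The phase observations now follow \eqref{eq:phase} exactly. Given them, $\Theta$ has a density $\varrho$ with respect to $\nu$, and $\int\varrho^2d\nu\le\exp(d^{1-\eps/2})$. We condition on the phase observations from here on. Second, replace the output densities of Lemma~\ref{lem:channel} by $(1+2f_i+2\cR_i)\varphi$, where $i$ now indexes observations and we set $\cR_i=0$ if \eqref{eq:omega} fails.

Let $\Lambda_\Theta$ be the ratio of the product of these densities to the target $\prod_i(1+2f_i)\varphi$. Under the target, $\E\Lambda_\Theta=1$ and
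\[
\E\Lambda_\Theta\Lambda_{\Theta'}=\prod_i\Big(1+4\int\frac{\cR_i\cR_i'}{1+2f_i}\varphi\Big).
\]
By Mehler's formula, polynomials on $W$ and $W'$ whose Hermite degrees are at least $L$ have correlation at most $\Gamma^L$ in absolute value. Apply this for fixed $z$, and use $1+2f_i\ge1/2$ and Lemma~\ref{lem:correction}. The result is
\begin{equation}
\label{eq:second}
\E\Lambda_\Theta\Lambda_{\Theta'}\le\exp(\Gamma^Ld^{1-\eps/2}).
\end{equation}
Integrate \eqref{eq:second} against $\varrho(\Theta)\varrho(\Theta')\,d\nu\,d\nu$. The region $\Gamma\le d^{-\eps/10}$ contributes at most $1+o(1)$, because $\eps L\ge10$. By the Cauchy--Schwarz inequality and \eqref{eq:overlap}, its complement contributes at most
\[
\exp\big(2d^{1-\eps/2}-\tfrac c2d^{1-\eps/5}\big)=o(1).
\]
Hence $\int\Lambda_\Theta\varrho\,d\nu\to1$ in $L^2$. Averaging over the coins proves the first statement.

For the second, note that $v^\top v_S=\omega$ and that $v_S-\omega v\in W$ has norm at most one. By \eqref{eq:v0}, it suffices to show that $|\widehat v^\top P_{E_0}v_S|\le d^{-\eps/10}$, where $P_{E_0}$ is the orthogonal projection. If $\Theta\sim\nu$ is independent of a sample from the target, this fails with probability at most $\exp(-cd^{1-\eps/5})$. Relative to that product law, our law has density $\varrho\Lambda_\Theta$, whose second moment is at most $\exp(2d^{1-\eps/2})$ by \eqref{eq:second}. The Cauchy--Schwarz inequality gives \eqref{eq:transfer}.
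\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Suppose that circuits of size $d^{c_0}$ achieve $\PP(|\widehat v^\top v|\ge\delta)\ge\delta$ for a constant $\delta>0$ and infinitely many $d$. Fix any $k$. Run Algorithm~\ref{alg}, apply the estimator, and report all $j\in[m]$ with $|\widehat v^\top R_j|\ge t$.

By Theorem~\ref{thm:reduction} and \eqref{eq:omega}, with probability at least $\delta-o(1)$ we have $|\widehat v^\top v_S|\ge\delta\sqrt t/4$. In that event some $j\in S$ is reported. At most $t^{-2}=o(m)$ indices are reported in all. The procedure is invariant in law under permutations that preserve $S$. Hence each $j\in S$ is reported with probability at least $\delta/k-o(1)$, and each $j\notin S$ with probability $o(1)$. Repeat it independently $\lceil B^2\rceil$ times. By Hoeffding's inequality, the $k$ most frequently reported indices form $S$ with probability $1-o(1)$.

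It remains to bound the circuit size. The variables of Section~\ref{sec:hide} and the phase observations are drawn without looking at the examples. In Lemma~\ref{lem:channel}, we can draw in advance a value of $x_j$ for each possible $a_j$, and a value of $x_0$ or an acceptance decision for each possible $b$. By averaging, all this randomness can be fixed and stored in the circuit. What is left consists of table lookups, matrix--vector products and calls to the estimator. Working with $d$ more bits than the estimator reads changes the above probabilities by $o(1)$, because the densities in \eqref{eq:model} are at most $2d^C\varphi$.

The circuit therefore has size $m^c$, where $c$ depends on $C$ and $c_0$ but not on $k$. We may also take $q\le m^c$. Since $k$ was arbitrary, this contradicts Assumption~\ref{ass:parity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CR}]
Put $\eta_0=d^{-\eps/8}$ and $\tau=r/\eta_0$, and write $\beta=\tau v$. The responses have density $p_\tau$ and are independent of $v$. Given them, the covariates follow \eqref{eq:model} with $g_i=g_{Y_i}$, where
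\[
g_y(z)=p(y-\tau z)/p_\tau(y)-1 .
\]
We show that Assumption~\ref{ass:weak} holds with probability $1-o(1)$, with $\eps/10$ in place of $\eps$.

\emph{Polynomial bounds.} By Markov's inequality, with probability $1-o(1)$ all responses lie in an interval of length $d^{O(1)}$. Hence, with probability $1-o(1)$, all satisfy $p_\tau(Y_i)\ge d^{-C'}$ for a large constant $C'$. For such responses $g_y$ is polynomially bounded and Lipschitz.

\emph{Low-degree information.} Put $s^2=\tau^2-r^2$, and represent $Y=U+sG$ with independent $U\sim p_r$ and $G\sim\varphi$. For $l\ge1$, integration by parts and $p_\tau^{(l)}=p_r'*\varphi_s^{(l-1)}$ give
\[
\int g_y\He_l\varphi=(-\tau)^l\frac{p_\tau^{(l)}(y)}{p_\tau(y)}
=-\frac{\tau^l}{s^{l-1}}\E\Big\{\frac{p_r'}{p_r}(U)\He_{l-1}(G)\ \Big|\ Y=y\Big\}.
\]
By Jensen's inequality, the $l$th normalized Hermite coefficient of $g_Y$ has second moment at most $\tau^2I(r)(1-\eta_0^2)^{-(l-1)}/l$. Summing over $l\le D_0=\eta_0^{-2}$ gives
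\[
n\,\E\|g_Y^{\le D_0}\|^2=O\{Bn\tau^2I(r)\}=O(Bd^{1-3\eps/4}),
\]
and Markov's inequality gives the required bound.

\emph{Exceptional responses.} Let $J_y=[y-2B\tau,y+2B\tau]$. Call $y$ exceptional if
\[
4B\tau\int_{J_y}\{(\sqrt{p_r})'\}^2>\eta_0^2\,p_\tau(y).
\]
Integrating over $y$ shows that the expected number of exceptional responses is at most $4B^2n\tau^2I(r)/\eta_0^2\le4B^2d^{1-\eps/2}$. Markov's inequality applies again.

\emph{Regular responses.} For any other $y$ with $p_\tau(y)\ge d^{-C'}$, the oscillation of $\sqrt{p_r}$ on $J_y$ is at most $\eta_0\sqrt{p_\tau(y)}$. Up to a negligible error, $p_\tau(y)$ is an average of $p_r$ over $J_y$. Thus
\begin{equation}
\label{eq:flat}
p_r=\{1+O(\eta_0)\}\,p_\tau(y)\quad\text{on }J_y .
\end{equation}
If $|x|\ge2Br$, then $p$ is monotone on $[x-2Br,x+2Br]$. So $p(x)$ lies between $p_r(x-Br)$ and $p_r(x+Br)$, up to a negligible error. It follows that $p(x)=\{1+O(\eta_0)\}p_\tau(y)$ whenever $|x|\ge2Br$ and $|x-y|\le3B\tau/2$.

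Suppose that the central interval $[-2Br,2Br]$ meets $[y-B\tau,y+B\tau]$. On the central interval, unimodality gives
\[
p\ge\min\{p(-2Br),p(2Br)\}\ge\{1-O(\eta_0)\}p_\tau(y).
\]
Its mass under $p$ is at most $2\int_{-3Br}^{3Br}p_r=O(Br)p_\tau(y)$, by \eqref{eq:flat}. Since $r/\tau=\eta_0$, in all cases
\[
g_y\ge-O(\eta_0)\ \text{ on }[-B,B],\qquad\int_{-B}^B|g_y|=O(B\eta_0),
\]
which is (B). If $p(0)\le(1+d^{-\eps})p_r(0)$, then \eqref{eq:flat} also bounds $p$ from above on the central interval, so $|g_y|=O(\eta_0)$ on $[-B,B]$. As $g_y$ is unimodal, (A) follows.

Finally, suppose that an efficient estimator has $|\widehat\beta-\beta|\le r$ with probability bounded away from zero along a subsequence. We can then fix responses that satisfy Assumption~\ref{ass:weak} and for which the conditional probability is still bounded away from zero. Since $r=o(\tau)$, the direction of $\widehat\beta$ has correlation $1-o(1)$ with $v$ on this event. This contradicts Theorem~\ref{thm:general}.
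\end{proof}

\end{document}
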